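# QUANTUM CORRESPONDENCES AND THE STANDARD CONJECTURES

Claude

*Autonomous unpublished manuscript*

**Abstract.** The matrix correlators of [LoMa2] act upon the cohomology of a projective manifold by algebraic correspondences. We prove that each of three properties of the resulting pencil of flat connections implies Grothendieck's standard conjectures. The first is semisimplicity of quantum cohomology at an algebraic parameter; in this case the algebraic classes on all powers of the manifold are precisely the invariants of a finite group. The second is a vanishing condition on the grading operator. The third is complete reducibility of the quantum differential equation of a Fano manifold. It shows that for Fano manifolds the standard conjectures follow from mirror symmetry.

## §0. Introduction and summary

In [LoMa1] and [LoMa2], representations of the one–component of the extended modular operad were identified with pencils of flat connections. It was also pointed out that the operad can be linearized by passing to motives. Here we ask what the pencil of a projective manifold knows about its algebraic cycles. We first recall the two subjects involved and then describe the results.

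**0.1. The standard conjectures.** Let $X$ be a connected complex projective manifold of dimension $n\ge1$. Put $H=H^*(X,\mathbf Q)$ and $(x,y)=\int_Xx\cup y$. A class is *algebraic* if it is a rational combination of classes of subvarieties, possibly of different dimensions. Denote by $N\subset H$ the space of algebraic classes. Denote by $\mathcal A\subset\operatorname{End}H$ the algebra of operators induced by algebraic classes on $X\times X$.

Let $L$ be multiplication by an ample class, and let $\mu$ act on $H^k$ as $(k-n)/2$. By the hard Lefschetz theorem there is a unique operator $\Lambda$ of degree $-2$ with $[L,\Lambda]=2\mu$. The conjecture of Lefschetz type is the assertion
$$B(X):\qquad \Lambda\in\mathcal A .$$
It does not depend on $L$. Over $\mathbf C$ it implies all the standard conjectures for all powers of $X$. In particular, the Künneth projectors are then algebraic, and homological equivalence coincides with numerical equivalence ([Kl], [Li]).

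The difficulty is to construct correspondences that lower the degree. Rational curves produce such correspondences, and we will give conditions under which they produce enough of them.

**0.2. Quantum correspondences.** Let $I_\beta(a_1,\dots,a_m)$ be the genus zero Gromov–Witten invariants of $X$, for $\beta\in H_2(X,\mathbf Z)/\text{torsion}$. They are given by algebraic classes on $X^m$ ([Be]). For $a_1,\dots,a_m\in N$, $m\ge 1$, define the *matrix correlator* by
$$(\langle a_1,\dots,a_m\rangle_\beta\,x,\;y)=I_\beta(x,a_1,\dots,a_m,y).\tag{0.1}$$
It is self–adjoint and belongs to $\mathcal A$. Let $\mathcal G\subset\mathcal A$ be the algebra generated by these operators. It contains $1$ and $L$, because $\langle a\rangle_0$ is the cup product with $a$.

Choose a graded subspace $P\subset N$ with a homogeneous basis $\Delta_a$, and put $\tau=\sum x^a\Delta_a$. Let $K$ be an algebraic closure of the fraction field of the ring of formal series in the $x^a$ and the $q^\beta$, with $\beta$ effective. The algebra $QH_P$ is $H\otimes K$ with the product
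$$(a*b,c)=\sum_{\beta,m}\frac{q^\beta}{m!}\,I_\beta(a,b,c,\underbrace{\tau,\dots,\tau}_m).\tag{0.2}$$
For $P=0$ this is the small quantum cohomology. The operators (0.1) with arguments in $P$ are the Taylor coefficients of the corresponding solution to the commutativity equations, in the sense of [LoMa2], §5. Finally, put
$$E=c_1(X)+\sum_a\Bigl(1-\tfrac12\deg\Delta_a\Bigr)x^a\Delta_a,\qquad U=E*\ \in\ \mathcal G\otimes K .$$

**0.3. Main results.** We prove that $X$ satisfies the standard conjectures in each of the following cases.

(i) *The algebra $QH_P$ is semisimple for some $P\subset N$* (Theorem 3.1). In this case there is a finite group whose invariants are exactly the algebraic classes on all powers of $X$. If $X$ has no odd cohomology, it suffices to check semisimplicity on the ring of cycles modulo numerical equivalence.

(ii) *The diagonal blocks of $\mu$ with respect to the spectral decomposition of $U$ are nilpotent on the transcendental cohomology* (Theorem 2.2). This happens when the transcendental part of each block is irreducible under the Hodge group or under monodromy.

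(iii) *$X$ is Fano and its quantum differential equation is completely reducible* (Theorem 4.2). This happens whenever the equation comes from a proper Landau–Ginzburg model.

For $P=0$, the hypothesis in (i) depends only on Gromov–Witten invariants, and so does complete reducibility in (iii). Thus properties of the underlying symplectic manifold force the existence of algebraic cycles.

**0.4. Earlier work, and what is not proved.** The conjecture $B(X)$ is known for curves, surfaces and abelian varieties ([Kl], [Li]), and for a number of other classes of varieties, see [Ar], [ChMar].

Dubrovin's conjecture [Du] predicts that a manifold with semisimple quantum cohomology has a full exceptional collection, and hence a motive of Tate type. The main general result in this direction is due to Hertling, Manin and Teleman [HMT]. They prove that generic semisimplicity of the even quantum cohomology forces $h^{p,q}=0$ for $p\neq q$; see [BGL] for recent applications. Their conclusion concerns Hodge structures, whereas Theorem 3.1 concerns cycles. The Hodge–theoretic study of the spectral blocks of $U$ is the subject of the theory of atoms [KKPY].

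Three ingredients below are not new. Lemma 1.2.1 is essentially due to O. Smirnov [Sm], and the use of the radical of $\mathcal A$ goes back to Jannsen [Ja]. Proposition 2.3 is the vanishing at coalescing eigenvalues studied in [CDG]. The argument in 3.3 is Krasner's Galois correspondence for relations on a finite set. We include the proofs that we need.

Our results are criteria. We do not prove that every Fano manifold satisfies one of them, and we do not exhibit an individual variety for which $B(X)$ was previously open. In (i) the parameter must be algebraic, and we do not prove that the finite group is trivial. Its triviality is equivalent to the Hodge conjecture for $X$.

**0.5. Contents of the paper.** In §1 we show that a failure of $B(X)$ produces a subspace of $H$ that is stable under all correspondences and on which $\mu$ has positive trace. In §2 we compute this trace from the pencil. In §3 we treat semisimple quantum cohomology, and in §4 Fano manifolds.

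## §1. Isotropic submodules

**1.1. Admissible algebras.** The algebra $\mathcal A$ is graded. Its homogeneous elements have even degree and are morphisms of Hodge structures, up to Tate twist. Transposition of correspondences is an anti–automorphism $a\mapsto a^t$ of $\mathcal A$, and $(ax,y)=(x,a^ty)$.

Call a subalgebra $\mathcal B\subset\mathcal A$ *admissible* if it is graded, stable under transposition, and contains $1$ and $L$. Both $\mathcal A$ and $\mathcal G$ are admissible.

**1.2. Proposition.** *Let $\mathcal B$ be admissible, and assume that $\Lambda\notin\mathcal B$. Then there is a nonzero graded $\mathcal B$–stable subspace $W\subset H$ with the following properties.*

*(a) $\operatorname{tr}(\mu|W)>0$.*

*(b) No projector of $H\otimes\mathbf C$ onto $W\otimes\mathbf C$ commutes with $L$.*

*If $\mathcal B=\mathcal A$, one can choose $W$ orthogonal to $N$.*

We start with two lemmas.

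**1.2.1. Lemma.** *A semisimple admissible algebra $\mathcal B$ contains $\Lambda$.*

**Proof.** The commutant $\mathcal B'$ of $\mathcal B$ in $\operatorname{End}H$ is graded and semisimple, and $\mathcal B''=\mathcal B$. The triple $(L,2\mu,\Lambda)$ makes $\operatorname{End}H$ an $\mathfrak{sl}_2$–module in which weight equals degree.

Elements of $\mathcal B'$ are killed by $\operatorname{ad}L$, so $\mathcal B'$ has no components of negative degree. Its components of positive degree therefore form a nilpotent ideal, which must vanish. Thus $\mathcal B'$ consists of highest weight vectors of weight zero. Such vectors are also killed by $\operatorname{ad}\Lambda$, so $\Lambda\in\mathcal B''=\mathcal B$. ∎

**1.2.2. Lemma.** *Let $W=\bigoplus W^k\subset H$ be a nonzero $L$–stable graded subspace. Assume that each $W^k$ is a Hodge substructure and that $(W,W)=0$. Then $W$ has the properties 1.2 (a), (b).*

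**Proof.** By the hard Lefschetz theorem, the maps
$$L^{n-k}:\ W^k\to W^{2n-k},\qquad k\le n,\tag{1.1}$$
are injective. We claim that at least one of them is not surjective.

Assume the contrary, and let $k$ be the smallest degree with $W^k\ne0$. Then $k\le n$ and $W^{2n-k+2}=0$, so $W^k$ consists of primitive classes. Choose a nonzero $x\in W^k\otimes\mathbf C$ of pure Hodge type. The Hodge–Riemann relations give $(L^{n-k}x,\bar x)\neq0$. Both arguments lie in $W\otimes\mathbf C$, which contradicts $(W,W)=0$.

Property (a) now follows from the formula
$$\operatorname{tr}(\mu|W)=\sum_{k<n}\frac{n-k}{2}\,\bigl(\dim W^{2n-k}-\dim W^k\bigr).$$

To prove (b), suppose that a projector $p$ onto $W\otimes\mathbf C$ commutes with $L$. Its degree zero component $p_0$ also commutes with $L$, takes values in $W\otimes\mathbf C$, and is the identity there. Write any $y\in W^{2n-k}$ as $L^{n-k}x$ with $x\in H^k$. Then $y=p_0y=L^{n-k}p_0x$. Hence all the maps (1.1) are surjective, a contradiction. ∎

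**1.2.3. Proof of Proposition 1.2.** Let $J$ be the Jacobson radical of $\mathcal B$. It is nilpotent, and it is nonzero by Lemma 1.2.1. Being stable under all automorphisms and anti–automorphisms of $\mathcal B$, it is graded and stable under transposition.

Take the largest $m$ with $J^m\ne0$ and put $W=J^mH$. This is a nonzero graded $\mathcal B$–stable subspace, and its components are Hodge substructures. For $j,j'\in J^m$ we have
$$(jx,j'y)=(x,j^tj'y)=0,$$
because $J^{2m}=0$. So Lemma 1.2.2 applies.

Now let $\mathcal B=\mathcal A$, and let $N_0=N\cap N^\perp$ be the space of numerically trivial classes. If $N_0\neq0$, use $N_0$ instead of $J^mH$. It is graded, $\mathcal A$–stable, isotropic and orthogonal to $N$, and it consists of Hodge classes. So Lemma 1.2.2 applies again.

Assume finally that $N_0=0$. For $a,b\in N$, the operator $r:y\mapsto(y,b)\,a$ belongs to $\mathcal A$. For $j\in J$, the operator $jr$ is nilpotent and has trace $(ja,b)$. Hence $(ja,b)=0$, so that $JN\subset N_0=0$. It follows that $(jx,a)=(x,j^ta)=0$ for all $x\in H$ and $a\in N$. Thus $J^mH$ is orthogonal to $N$. ∎

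## §2. The grading operator and the pencil

**2.1. Residual grading.** Fix $P\subset N$. Let $H\otimes K=\bigoplus_uH_u$ be the decomposition into generalized eigenspaces of $U$. The corresponding projectors $\pi_u$ are polynomials in $U$, so they are self–adjoint and belong to $\mathcal G\otimes K$. Put
$$\mu_0=\sum_u\pi_u\,\mu\,\pi_u .\tag{2.1}$$
Since $\mu$ is skew–adjoint, so is $\mu_0$.

By a *splitting* we mean an orthogonal decomposition $H=H_0\oplus H_1$ into graded subspaces such that $H_0\subset N$ and $H_0\otimes K$ is $U$–stable. The choice $H_0=0$ is allowed. For any splitting, $H_1\otimes K$ is stable under $U$ and $\mu_0$, and $N^\perp\subset H_1$.

**2.2. Theorem.** *(a) $B(X)$ holds if and only if $\operatorname{tr}(\mu_0|W\otimes K)=0$ for every graded $\mathcal A$–stable subspace $W\subset H$.*

*(b) If $\mu_0$ is nilpotent on $H_1\otimes K$ for some splitting, then $B(X)$ holds.*

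*(c) If $\mu_0$ is nilpotent on all of $H\otimes K$, then $\Lambda\in\mathcal G$.*

**2.2.1. Corollary.** *Let $H=H_0\oplus H_1$ be a splitting. Let a group act linearly on $H_1\otimes K$, commuting with $\mu$ and $U$. If it acts irreducibly on every nonzero space $H_u\cap(H_1\otimes K)$, then $B(X)$ holds.*

One may take the $K$–points of the Hodge group. One may also take the monodromy group of a smooth projective family containing $X$, provided that it fixes $P$ and all curve classes and preserves $H_1$.

**Deduction of the Corollary.** By Schur's lemma, $\mu_0$ is a scalar on each of these spaces. The spaces are mutually orthogonal, so the pairing is nondegenerate on each of them. A skew–adjoint scalar is zero, and 2.2 (b) applies. ∎

**Proof of Theorem 2.2.** Let $W$ be graded and $\mathcal G$–stable. Then $W\otimes K$ is stable under $\mu$ and under all $\pi_u$. Therefore
$$\operatorname{tr}(\mu|W)=\sum_u\operatorname{tr}(\pi_u^2\,\mu\,|\,W\otimes K)=\operatorname{tr}(\mu_0|W\otimes K).\tag{2.2}$$

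If $B(X)$ holds and $W$ is $\mathcal A$–stable, then $2\mu=[L,\Lambda]$ is a commutator on $W$, so (2.2) vanishes.

If $B(X)$ fails, Proposition 1.2 gives a graded $\mathcal A$–stable subspace $W\subset N^\perp\subset H_1$ for which (2.2) is positive. This proves (a) and (b). For (c), apply Proposition 1.2 to $\mathcal B=\mathcal G$. ∎

From now on, *semisimple* means that $QH_P$ is a product of copies of $K$. Odd classes have square zero, so this implies $H^{\rm odd}=0$. By the theorem of [HMT] quoted in 0.4, it is enough to require semisimplicity of the even part.

**2.3. Proposition.** *If $QH_P$ is semisimple, then $\mu_0=0$.*

**Proof.** Consider the symmetric $K$–multilinear form
$$C(a,b,c,v)=\sum_{\beta,m}\frac{q^\beta}{m!}\,I_\beta(a,b,c,v,\tau,\dots,\tau),$$
and put $\delta=\mu+n/2$. We use three identities from the genus zero axioms ([KoMa], [Ma]).

(i) The identity axiom gives $C(a,b,c,1)=0$.

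(ii) Differentiating the associativity equations in the direction $v$ shows that
$$C(a,b,c*d,v)+C(c,d,a*b,v)$$
is symmetric in $a,b,c,d$.

(iii) The dimension and divisor axioms give
$$\bigl(\delta(a*b)-\delta a*b-a*\delta b,\ c\bigr)=-C(a,b,c,E).$$

Let $e_i$ be the primitive idempotents of $QH_P$, and write $E=\sum u_ie_i$. For distinct $i,j,k$, compare (ii) for the quadruples $(e_i,e_j,e_k,e_k)$ and $(e_i,e_k,e_j,e_k)$. This gives $C(e_i,e_j,e_k,v)=0$ for all $v$. Together with (i) and $1=\sum e_k$, it gives
$$C(e_i,e_i,e_j,e_j)=-C(e_i,e_i,e_i,e_j),\qquad i\ne j .$$
Now put $a=b=e_i$ and $c=e_j$ in (iii). We obtain
$$(\mu e_i,e_j)=(u_j-u_i)\,C(e_i,e_i,e_i,e_j),\qquad i\neq j .$$
Moreover, $(\mu e_i,e_i)=0$ because $\mu$ is skew–adjoint. Thus $(\mu e_i,e_j)=0$ whenever $u_i=u_j$. This says that $\mu_0=0$. ∎

## §3. Semisimple quantum cohomology and finite groups

The subspace $N\otimes K$ is a subalgebra of $QH_P$. Since $(x*a,b)=(x,a*b)$, the subspace $N_0\otimes K$ is an ideal in it. We call the quotient the *numerical quantum ring*. Its underlying space is the space of cycles on $X$ modulo numerical equivalence, with coefficients in $K$.

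**3.1. Theorem.** *Assume that for some $P\subset N$ one of the following conditions holds.*

*(i) $QH_P$ is semisimple.*

*(ii) $H^{\rm odd}=0$, and the numerical quantum ring is semisimple.*

*Then:*

*(a) $\Lambda\in\mathcal G$. In particular, all powers of $X$ satisfy the standard conjectures.*

*(b) There is a finite group $\Gamma$ of graded ring automorphisms of $H\otimes\overline{\mathbf Q}$ with the following property. For every $m$, a class in $H^*(X^m,\mathbf Q)=H^{\otimes m}$ is algebraic if and only if it is $\Gamma$–invariant.*

*(c) The group $\Gamma$ permutes the primitive idempotents of $QH_P$ faithfully, and preserves the eigenvalues of $U$ on them.*

**3.1.1. Corollary.** *Under these assumptions every class $v\in H$ is a sum of Hodge classes. Its norm*
$$\prod_{\gamma\in\Gamma}\gamma v\in\operatorname{Sym}^{|\Gamma|}H$$
*is an algebraic class on $X^{|\Gamma|}$. The Hodge conjecture holds for $X$ if and only if $\Gamma=1$, and then it holds for all powers of $X$. This is the case if $U$ has simple spectrum.*

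**Deduction of the Corollary.** The proof below identifies $\Gamma$ with the group of $\overline{\mathbf Q}$–points of the $\mathbf Q$–group that fixes all algebraic classes on all powers of $X$. The Hodge group is connected and fixes these classes, so it is trivial. The norm is invariant under $\Gamma$ and under $\operatorname{Gal}(\overline{\mathbf Q}/\mathbf Q)$, so it is algebraic by (b). The remaining statements follow from (b) and (c). ∎

We prove the theorem in 3.2 and 3.3. In both cases (i) and (ii) there is no odd cohomology. Let $\alpha\in N\otimes K$ be the image of the diagonal class under the quantum multiplication. This is the quantum Euler class of [Ab], and it satisfies
$$(\alpha,x)=\operatorname{tr}(x*)\qquad\text{for all }x\in QH_P.\tag{3.1}$$

**3.2. Condition (ii) implies (i).** Let $x\in N_0\otimes K$. By (3.1), all positive powers of the operator $x*$ have trace zero, so $x$ is nilpotent. By (ii), the ideal $N_0\otimes K$ is therefore exactly the nilradical of $N\otimes K$.

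For a primitive idempotent $e$ of $N\otimes K$, we can thus write $e*\alpha=ce+\nu$ with $c\in K$ and $\nu\in N_0\otimes K$. We have $(\nu,1)=0$, whereas
$$(e*\alpha,1)=\operatorname{tr}(e*)=\dim(e*QH_P)\neq0 .$$
Hence $c\neq0$ for every $e$, and $\alpha$ is invertible. The trace form of $QH_P$ equals $(\alpha*x,y)$, so it is nondegenerate. Therefore $QH_P$ is semisimple.

Statement (a) now follows from Proposition 2.3 and Theorem 2.2 (c).

**3.3. Construction of the group.** Put $V=QH_P$. Let $e_1,\dots,e_d$ be its primitive idempotents, and put $\Omega=\{1,\dots,d\}$. Identify $V^{\otimes m}$ with the algebra of $K$–valued functions on $\Omega^m$. Let $A^m\subset V^{\otimes m}$ be the $K$–span of the algebraic classes on $X^m$.

The spaces $A^m$ are stable under tensor products and permutations of factors. They also have the following properties.

(A) *Each $A^m$ is a subalgebra containing the constants.* Indeed, the quantum product is a $K$–linear combination of algebraic correspondences.

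(B) *Summation over one variable maps $A^m$ to $A^{m-1}$.* By (3.1), $(\alpha,e_i)=1$ for all $i$. So summation is contraction with the algebraic class $\alpha$.

(C) *The characteristic function $\varepsilon$ of the diagonal of $\Omega^2$ lies in $A^2$.* To see this, put $\theta_i=(e_i,e_i)$. The diagonal class of $X$ is $\sum\theta_i^{-1}e_i\otimes e_i$, and $\alpha=\sum\theta_i^{-1}e_i$. The inverse of $\alpha$ is a polynomial in $\alpha$, so it lies in $A^1$. Multiplying the diagonal class by $\alpha^{-1}\otimes1$ gives $\varepsilon$.

By (A), the algebra $A^d$ consists of all functions that are constant on the blocks of a certain partition of $\Omega^d$. Identify a permutation $\gamma$ of $\Omega$ with the point $(\gamma(1),\dots,\gamma(d))$. The set of permutations is a union of blocks, because its characteristic function is
$$\prod_{s<t}\bigl(1-\varepsilon(\omega_s,\omega_t)\bigr)\in A^d .$$
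Let $\Gamma$ be the block containing the identity permutation, and let $\chi\in A^d$ be its characteristic function.

*Every $f\in A^m$ is invariant under every $\gamma\in\Gamma$.* For fixed $i_1,\dots,i_m\in\Omega$, consider the function
$$\omega\mapsto f(\omega_{i_1},\dots,\omega_{i_m})=\sum_{y\in\Omega^m}f(y)\prod_{s=1}^m\varepsilon(y_s,\omega_{i_s}).$$
It lies in $A^d$ by (A)–(C), so it is constant on $\Gamma$. This is the required invariance.

Conversely, a permutation that fixes all the $A^m$ fixes $\chi$, and therefore belongs to $\Gamma$. So $\Gamma$ is the group of all such permutations.

*Every $\Gamma$–invariant function on $\Omega^m$ lies in $A^m$.* For fixed $i_1,\dots,i_m$, the function
$$y\mapsto\sum_{\omega\in\Omega^d}\chi(\omega)\prod_{s=1}^m\varepsilon(y_s,\omega_{i_s})$$
lies in $A^m$. It is a nonzero multiple of the characteristic function of the orbit of $(i_1,\dots,i_m)$. Such functions span the invariants. Thus
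$$A^m=(V^{\otimes m})^\Gamma\qquad\text{for all }m.\tag{3.2}$$

It remains to descend from $K$ to $\overline{\mathbf Q}\subset K$. Let $G\subset GL(H)$ be the algebraic $\mathbf Q$–group fixing all algebraic classes on all powers of $X$. An element of $G(K)$ fixes the diagonal class and the tensor (0.2). Hence it is an automorphism of the algebra $V$ and permutes the $e_i$. Therefore $G(K)=\Gamma$. Since this group is finite, it equals $G(\overline{\mathbf Q})$.

The group $G$ commutes with all algebraic correspondences. These include the cup product and, by (a), the operator $\mu$. So $\Gamma$ acts by graded ring automorphisms, and (b) follows from (3.2). Finally, $\Gamma$ fixes $E\in A^1$, which proves (c). ∎

**3.4. Remark.** Gromov–Witten classes of $X$ alone cannot prove that $\Gamma=1$. For a quadric of even dimension at least four, they are all invariant under the monodromy reflection that interchanges the two families of maximal linear subspaces. The classes of these subspaces are algebraic, but they are not invariant.

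## §4. Fano manifolds and mirror symmetry

**4.1. The quantum differential equation.** Let $X$ be Fano, and take $L=c_1(X)\cup$. For $d\geq0$ put
$$U_d=\sum_{c_1(X)\cdot\beta=d}\langle c_1(X)\rangle_\beta\ \in\ \mathcal G .$$
This is a finite sum, and $U_d$ has degree $2-2d$. Hence $U_d=0$ for large $d$. Also $U_0=L$. The restriction of the pencil to the anticanonical line gives the operator
$$\nabla=t\frac{d}{dt}-U(t),\qquad U(t)=\sum_{d\ge0}t^dU_d .\tag{4.1}$$
It makes $H\otimes\mathbf C(t)$ a differential module over $\mathbf C(t)$. A differential module is *completely reducible* if every submodule has a complementary submodule.

In this section, a *splitting* is an orthogonal graded decomposition $H=H_0\oplus H_1$ such that $H_0\subset N$ and $H_0$ is stable under all $U_d$. Then $H_1\otimes\mathbf C(t)$ is a differential submodule.

**4.2. Theorem.** *Let $X$ be a Fano manifold.*

*(a) If $H_1\otimes\mathbf C(t)$ is completely reducible for some splitting, then all powers of $X$ satisfy the standard conjectures.*

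*(b) If $H\otimes\mathbf C(t)$ is completely reducible, then $\Lambda$ is a noncommutative polynomial in the $U_d$ with rational coefficients.*

To state the corollary, let $Y$ be a smooth quasi–projective variety and $f:Y\to\mathbf A^1$ a projective morphism. The cohomology modules of the direct image $f_+\mathcal O_Y$ are modules over the Weyl algebra $\mathbf C\langle w,\partial_w\rangle$. Apply the Fourier transform $t=\partial_w$, $\partial_t=-w$, and tensor with $\mathbf C(t)$ over $\mathbf C[t]$. Call the results the *Landau–Ginzburg modules* of $(Y,f)$. These are the differential equations satisfied by the oscillatory integrals of $f$.

Mirror symmetry with a proper potential predicts that (4.1) arises in this way, up to twists of rank one; cf. [KKP]. The following weak form of this prediction is enough for us.

**4.2.1. Corollary.** *Let $X$ be a Fano manifold. Assume that, for some splitting, $H_1\otimes\mathbf C(t)$ is a direct sum of subquotients of Landau–Ginzburg modules, each tensored with a differential module of rank one. Then all powers of $X$ satisfy the standard conjectures.*

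**Deduction of the Corollary.** By the decomposition theorem ([BBD], 6.2.5) and the Riemann–Hilbert correspondence, the cohomology modules of $f_+\mathcal O_Y$ are direct sums of simple modules. The Fourier transform comes from an automorphism of the Weyl algebra, so it preserves simplicity. Localization takes a simple module to a simple module or to zero.

Hence Landau–Ginzburg modules are completely reducible. This property is inherited by subquotients, twists of rank one and direct sums. It remains to apply 4.2 (a). ∎

**Proof of Theorem 4.2.** In case (a), put $\mathcal B=\mathcal A$. In case (b), put $H_1=H$ and let $\mathcal B$ be the algebra generated by $1$ and the $U_d$. The latter algebra is admissible, because its generators are homogeneous and self–adjoint, and $U_0=L$.

Suppose that $\Lambda\notin\mathcal B$, and take $W$ as in Proposition 1.2. In case (a), choose it orthogonal to $N$. In both cases $W\subset H_1$, and $W$ is stable under all $U_d$. So $W\otimes\mathbf C(t)$ is a differential submodule of $H_1\otimes\mathbf C(t)$.

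By assumption, this submodule has a complement. Adding $H_0\otimes\mathbf C(t)$ to the complement, we obtain a projector $p(t)$ of $H\otimes\mathbf C(t)$ onto $W\otimes\mathbf C(t)$ that commutes with $\nabla$. That is,
$$t\frac{dp}{dt}=[U(t),p].\tag{4.2}$$

Let $t^kp_k$, with $p_k\ne0$, be the lowest term of the Laurent expansion of $p$ at $t=0$. By (4.2),
$$k\,p_k=[L,p_k].$$
The operator $\operatorname{ad}L$ is nilpotent, so $k=0$. Thus $p$ is regular at zero, and $p(0)$ commutes with $L$.

Since $W$ does not depend on $t$, the operator $p(0)$ takes values in $W\otimes\mathbf C$ and is the identity there. This contradicts 1.2 (b). Hence $\Lambda\in\mathcal B$, which proves both statements. ∎

**4.3. Remark.** The operators $U_d$ and the class $c_1(X)$ are locally constant in smooth families. In case (b), the same polynomial therefore represents $\Lambda$ on every Fano manifold deformation equivalent to $X$.
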